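# Linear arboricity and edge colouring with polylogarithmic error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree $\Delta$ decomposes into $\Delta/2+O(\log^{18}\Delta)$ linear forests. The best previous error term depending only on $\Delta$ was $O(\sqrt\Delta\log^4\Delta)$. The proof also works for digraphs. It shows further that an $n$-vertex graph has list chromatic index at most $\Delta+O(\log^{18}\Delta+\log n)$, and it improves the exponent in the best known bound on the chromatic index of linear hypergraphs. The main tool is a version of the Rödl nibble that restores an exact fractional solution after every step.

## 1. Introduction

A *linear forest* is a vertex-disjoint union of paths. The *linear arboricity* $\operatorname{la}(G)$ is the least number of linear forests that partition $E(G)$. Akiyama, Exoo and Harary [1] conjectured that $\operatorname{la}(G)\le\lceil(\Delta+1)/2\rceil$ for every graph of maximum degree $\Delta$. Draganić and Krivelevich [8] recently proved this for binomial random graphs of every density. For arbitrary $n$-vertex graphs, the known upper bounds on $\operatorname{la}(G)-\Delta/2$ are as follows.

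| Authors | Error term |
|---|---|
| Alon [2] | $O(\Delta\log\log\Delta/\log\Delta)$ |
| Alon and Spencer [4] | $O(\Delta^{2/3}\log^{1/3}\Delta)$ |
| Ferber, Fox and Jain [9] | $O(\Delta^{2/3-c})$ for some $c>0$ |
| Lang and Postle [18] | $O(\sqrt\Delta\log^4\Delta)$ |
| Christoph, Draganić, Girão, Hurley, Michel and Müyesser [7] | $O(\log n)$ |

We obtain a polylogarithmic error term that does not depend on $n$. Throughout, $\Delta\ge2$, graphs are finite and simple, and digraphs have no loops or parallel arcs.

**Theorem 1.** *Every graph $G$ of maximum degree at most $\Delta$ satisfies*
$$\operatorname{la}(G)\le \Delta/2+O(\log^{18}\Delta).$$
*Every digraph with all in- and out-degrees at most $\Delta$ decomposes into $\Delta+O(\log^{18}\Delta)$ subgraphs, each a vertex-disjoint union of directed paths.*

For undirected graphs with $\log n=o(\log^{18}\Delta)$, the bound of [7] remains stronger. For general digraphs we know of no earlier error term of order $o(\sqrt\Delta)$.

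The List Edge Colouring Conjecture predicts that the list chromatic index $\chi'_\ell(G)$ equals the chromatic index, and so is at most $\Delta+1$. Galvin [10] proved it for bipartite graphs. Following Kahn [15] and Häggkvist and Janssen [14], Molloy and Reed [19] proved the best known general bound, $\Delta+O(\sqrt\Delta\log^4\Delta)$. We improve this whenever $\log n=o(\sqrt\Delta\log^4\Delta)$.

**Theorem 2.** *Every $n$-vertex graph $G$ of maximum degree at most $\Delta$ satisfies*
$$\chi'_\ell(G)\le\Delta+O(\log^{18}\Delta+\log n).$$
*Lists of size $\Delta/2+O(\log^{18}\Delta+\log n)$ suffice for an edge colouring whose colour classes are linear forests.*

A hypergraph is *linear* if any two vertices lie in at most one edge. For linear $k$-uniform hypergraphs, Pippenger and Spencer [20] proved $\chi'\le(1+o(1))\Delta$. Molloy and Reed [19] obtained the error term $O(\Delta^{1-1/k}\log^4\Delta)$; see also Gould and Kelly [12]. For $k\ge3$ and $\Delta\ge\exp(\log^{\Omega(1)}n)$, Kang, Kühn, Methuku and Osthus [17] lowered the exponent by $\Theta(k^{-3})$. Their error term for Steiner triple systems and Latin squares is $O(n^{2/3-1/100})$.

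**Theorem 3.** *Every linear $k$-uniform hypergraph of maximum degree at most $\Delta$ has chromatic index at most*
$$\Delta+O_k\big(\Delta^{1-1/(k-1)}\log^{18}\Delta\big).$$
*In particular, every Steiner triple system of order $n$ has chromatic index $n/2+O(\sqrt n\log^{18}n)$, and every Latin square of order $n$ can be partitioned into $n+O(\sqrt n\log^{18}n)$ partial transversals.*

Up to logarithmic factors, this is the relative error that Alon, Kim and Spencer [3] obtained for a single matching.

### A common statement

An *instance* is one of the following.

* **Matching case.** A linear $k$-uniform hypergraph. The *ports* of an edge are its vertices.
* **Forest case.** A digraph, with $k=2$. Each vertex $v$ has two ports $v^+,v^-$. The edge directed from $u$ to $v$ has ports $u^+,v^-$.

In both cases every edge has $k$ ports, and two ports lie in at most one common edge. A partial edge colouring is *valid* if edges sharing a port have different colours and, in the forest case, there is no monochromatic directed cycle.

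**Theorem 4.** *For every $k\ge2$ there is a constant $C$ with the following property. Consider an instance in which every port lies in at most $\Delta$ edges. Give each edge a list of colours, and suppose that each colour belongs to at most $m$ distinct lists. If every list has size at least*
$$\Delta+C\big(\Delta^{1-1/(k-1)}\log^{18}\Delta+\log m\big),$$
*then all edges can be validly coloured from their lists.*

Equal lists are counted once, so $m=1$ for ordinary colouring. For arbitrary lists on a graph we may take $m=n^2$. Every graph has an orientation with all in- and out-degrees at most $\lceil\Delta/2\rceil$. Theorems 1–3 therefore follow from Theorem 4.

### The method

The nibble [21] colours a small random set of edges at each step. Degrees then fluctuate by about $\sqrt\Delta$, and the usual analysis pays for these fluctuations with extra colours. We instead maintain a fractional colouring whose constraints hold exactly. After each step we remove the fluctuations by changing each weight by a small relative amount.

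By duality, this correction exists if the random error is small against every dual vector. Section 3 shows that it suffices to control a family of test sets sparse enough for the local lemma. Section 4 uses this to perform one step. Section 5 iterates, processing the colours in batches of geometrically decreasing size.

Nibbles guided by fractional solutions go back to Kahn [16], and reweighting to improve regularity appears in the boosting technique of [11]. Our test sets are built with Maurey's sampling method and chaining, in the spirit of $\ell_1$ and cut sparsification [5, 6].

## 2. Tools

Logarithms are natural. We write $f\lesssim g$ for $f=O(g)$. Implied constants depend only on $k$, or only on $R$ in Section 3. Besides the inequalities of Chernoff and Bernstein, we use two results.

**Lemma 5** (local lemma; see [4] and [13]). *Let $\mathcal B$ be a finite family of events, each determined by a subset of a finite set of independent random variables. Write $F\sim B$ if the events $F,B$ share a random variable. Suppose $z_B\in(0,1)$ satisfy*
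$$\mathbb P(B)\le z_B\prod_{B'\sim B,\ B'\ne B}(1-z_{B'})\qquad(B\in\mathcal B).$$
*Then with positive probability no event of $\mathcal B$ occurs. Conditional on this, any event $F$ has probability at most $\mathbb P(F)\prod_{B\sim F}(1-z_B)^{-1}$.*

**Lemma 6** (Wu [22, Proposition 3.1]). *Let $F$ be a bounded function of finitely many independent Poisson variables with means $\lambda_j$. Let $\nabla_jF$ be the change in $F$ when the $j$th variable is increased by one. Suppose that $|\nabla_jF|\le b$ and $\sum_j\lambda_j(\nabla_jF)^2\le v$ always hold. Then for $t>0$,*
$$\mathbb P(|F-\mathbb EF|>t)\le2\exp\Big(-\frac t{2b}\log\Big(1+\frac{bt}v\Big)\Big)\le 2\exp\Big(-\frac{t^2}{2(v+bt)}\Big).$$

## 3. A sparse family of test sets

For $\beta\in\mathbb R^V$ and $i\subseteq V$, write $\beta[i]=\sum_{a\in i}\beta_a$.

**Lemma 7.** *Fix an integer $R\ge1$. Let $D$ be a sufficiently large integer and put $L=\log D$. Let $\Gamma$ be a graph on a finite set $V$ with maximum degree less than $D$. Let $I$ be a family of cliques of $\Gamma$, each of size at most $R$. Suppose that $A\in\mathbb R^{V\times V}$ and $\mu\in[1/D,1]^V$ satisfy*
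$$A_{ab}=0\ \text{ if }\operatorname{dist}_\Gamma(a,b)>1,\qquad \sum_b|A_{ab}|\le R,\qquad |A_{ab}|\le\mu_b.$$
*Then there is a family $\mathcal T$ of nonempty subsets of $I$, with costs $\omega(T)\ge L$, such that the following hold.*

*(i) For every $i\in I$, we have $\sum_{T\ni i}e^{-\omega(T)}\le R$.*

*(ii) Let $\beta\in\mathbb R^V$, $g=A\beta$ and $\varepsilon=\beta-g$. There are real numbers $(\alpha_T)_{T\in\mathcal T}$ with*
$$g[i]=\sum_{T\ni i}\alpha_T,\qquad\sum_{T\ni i}|\alpha_T|\le18\,|g[i]|\qquad(i\in I),\tag{1}$$
$$\sum_T|\alpha_T|\,\omega(T)\lesssim L^2\sum_b\mu_b|\beta_b|+L^{3/2}\sum_b\sqrt{\mu_b}\,|\varepsilon_b|.\tag{2}$$

**Proof.** Put $\kappa=1/(8R)$. Let $\operatorname{round}$ denote coordinatewise rounding to a nearest integer, with a fixed rule for ties.

**Step 1: codes and tests.** A *code* is a sequence $Q=(\nu_1,\nu_2,\dots)$ in $\mathbb Z^V$ with finitely many nonzero terms. Its *decoding* $(h_0,h_1,\dots)$ is defined by $h_t=0$ for all large $t$ and
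$$h_{t-1}=\operatorname{round}\big(A(2h_t+\kappa\nu_t)\big).$$
Its *trace* $S(Q)$ is the union of the supports of all the $\nu_t$ and $h_t$. Define
$$\operatorname{cost}(Q)=\sum_{(t,b):\,\nu_t(b)\ne0}\big(5tL+2\log|\nu_t(b)|\big)+\frac{|S(Q)|}D.$$
Join two points of $S(Q)$ if their distance in $\Gamma$ is at most $2$. Call $Q$ *connected* if this gives exactly one component.

Let $W$ be a component of $S(Q)$. The code $Q_W=(\nu_t1_W)_t$ has decoding $(h_t1_W)_t$. Indeed, if $a$ is within distance $1$ of $W$, then row $a$ of $A$ vanishes on $S(Q)\setminus W$, and $a\notin S(Q)\setminus W$. Otherwise row $a$ vanishes on $W$. The assertion follows by downward induction on $t$. Hence $Q_W$ is connected with trace $W$, and
$$\operatorname{cost}(Q)=\sum_W\operatorname{cost}(Q_W).$$

Let $\phi(z)=\operatorname{sign}(z)\max(|z|-2R,0)$. For each nonzero integer $u$, put
$$\psi_Q(i)=\phi(h_0[i])-2\phi(h_1[i]),\qquad T(Q,u)=\{i\in I:\psi_Q(i)=u\}.$$
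A clique meets at most one component of $S(Q)$. Therefore $T(Q,u)$ is the disjoint union of the sets $T(Q_W,u)$.

Let $\mathcal T$ consist of all nonempty sets $T(Q,u)$ with $Q$ connected. Let $\omega(T)$ be the least cost of a connected code producing $T$. The minimum exists because only finitely many codes have cost below any given bound. Clearly $\omega(T)\ge L$.

**Step 2: proof of (i).** Choose a random code $\mathbf Q$ with independent entries, where entry $(t,b)$ takes each value $u\neq0$ with probability $D^{-5t}u^{-2}$. This entry is nonzero with probability at most $4D^{-5t}$, so almost surely only finitely many entries are nonzero.

Let $Q$ be connected with trace $S$. Let $E_Q$ be the event that $\mathbf Q$ agrees with $Q$ at every $(t,b)$ with $\operatorname{dist}(b,S)\le t+2$. Then
$$\mathbb P(E_Q)\ge\prod_{\nu_t(b)\ne0}\frac{D^{-5t}}{\nu_t(b)^2}\ \prod_{t\ge1}(1-4D^{-5t})^{|S|D^{t+2}}\ge e^{-\operatorname{cost}(Q)}.$$

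The decoded values at a point $a$ depend only on entries $(t,b)$ with $\operatorname{dist}(a,b)\le t$. On $E_Q$, the two codes and their decodings thus agree at all points within distance $2$ of $S$. So $S$ is a component of $S(\mathbf Q)$, and $Q=\mathbf Q_S$.

It follows that, for fixed $a$, the events $E_Q$ with $a\in S(Q)$ are pairwise disjoint. The sum of $e^{-\operatorname{cost}(Q)}$ over these connected codes is therefore at most $1$. If $i\in T(Q,u)$, then $i$ meets $S(Q)$, and $u$ is determined by $Q$ and $i$. This proves (i).

**Step 3: sampling.** For $\nu\in\mathbb Z^V$, let $\operatorname{size}(\nu)=\sum_{b:\nu_b\ne0}(L+\log|\nu_b|)$. We claim that for every $\gamma\in\mathbb R^V$ there is $\nu\in\mathbb Z^V$, supported on $U=\{b:|\gamma_b|\ge\kappa\}$, with
$$\|A(\gamma-\kappa\nu)\|_\infty\le\tfrac14,\qquad\operatorname{size}(\nu)\lesssim\sum_{b\in U}\min(1,L\mu_b\gamma_b^2)\,(L+\log_+|\gamma_b|).\tag{3}$$

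Let $C_1$ be a large constant. Sample each $b\in U$ independently with probability $\pi_b=\min(1,C_1L\mu_b\gamma_b^2)$. For $b\in U$, set $X_b=\gamma_b/\pi_b$ if $b$ is sampled and $X_b=0$ otherwise. For $b\notin U$, set $X_b=\gamma_b$.

For each $a$, the sum $\sum_bA_{ab}(X_b-\gamma_b)$ has independent terms of mean zero. Each term has absolute value at most $1/(C_1L\kappa)$, and the total variance is at most $R/(C_1L)$. By Bernstein's inequality, the sum exceeds $1/8$ in absolute value with probability at most $D^{-4}$.

Each of these bad events shares random variables with fewer than $D^2$ others, so Lemma 5 applies with $z_B=2D^{-4}$. Conditional on avoiding them all, $b$ is sampled with probability at most $2\pi_b$. Some outcome therefore has $\|A(X-\gamma)\|_\infty\le1/8$ and
$$\sum_{b\text{ sampled}}(L+\log_+|\gamma_b|)\le2\sum_{b\in U}\pi_b(L+\log_+|\gamma_b|).$$
Obtain $\nu$ by rounding $X/\kappa$ towards zero. Then $\nu$ is supported on sampled points, and $\|A(X-\kappa\nu)\|_\infty\le R\kappa=1/8$. Since $|X_b|\le\max(|\gamma_b|,D/\kappa)$, we obtain (3).

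**Step 4: encoding $g$ at every scale.** Fix $\beta$ and put $M_b=\max(|\beta_b|,|g_b|)$. Below, $\delta$ ranges over all integer powers of $2$. We construct integer vectors $\nu^\delta,h^\delta$, from large $\delta$ to small, such that
$$v^\delta=A(2h^{2\delta}+\kappa\nu^\delta),\qquad h^\delta=\operatorname{round}(v^\delta),\qquad\|g/\delta-v^\delta\|_\infty\le\tfrac14.\tag{4}$$
These conditions imply that $\|g/\delta-h^\delta\|_\infty\le3/4$, and that $h^\delta_b=0$ whenever $|g_b|<\delta/4$.

If $\kappa\delta>\max_bM_b$, take $\nu^\delta=h^\delta=0$. Otherwise obtain $\nu^\delta$ by applying Step 3 to $\gamma=\beta/\delta-2h^{2\delta}$. Then (4) holds, because $g/\delta-v^\delta=A(\gamma-\kappa\nu^\delta)$.

We have $|\gamma_b|\le|\varepsilon_b|/\delta+3/2$, and $|\gamma_b|<\kappa$ whenever $M_b<\kappa\delta$. So $\nu^\delta$ and $h^\delta$ are supported on $\{b:M_b\ge\kappa\delta\}$. Writing $u_{b,\delta}=\max(1,|\varepsilon_b|/\delta)$, we get
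$$\sum_\delta\delta\operatorname{size}(\nu^\delta)\lesssim\sum_b\ \sum_{\delta\le M_b/\kappa}\delta\min(1,L\mu_bu_{b,\delta}^2)(L+\log u_{b,\delta}).$$

Fix $b$. The scales $\delta\ge|\varepsilon_b|$ contribute at most a constant times
$$LM_b\min(1,L\mu_b)\le L^2\mu_b|\beta_b|+L^{3/2}\sqrt{\mu_b}\,|\varepsilon_b|.$$
The other scales contribute
$$|\varepsilon_b|\sum_u\min(1/u,L\mu_bu)(L+\log u)\lesssim L^{3/2}\sqrt{\mu_b}\,|\varepsilon_b|.$$
Here $u>1$ runs through a geometric progression of ratio $2$. The estimate holds because the minimum decays geometrically on both sides of $u=(L\mu_b)^{-1/2}\le\sqrt D$. Thus $\sum_\delta\delta\operatorname{size}(\nu^\delta)\lesssim\Phi$, where $\Phi$ is the right side of (2).

Let $Q^\delta=(\nu^\delta,\nu^{2\delta},\nu^{4\delta},\dots)$. Its decoding is $(h^\delta,h^{2\delta},\dots)$, and
$$\operatorname{cost}(Q^\delta)\le5\sum_{t\ge1}t\operatorname{size}(\nu^{2^{t-1}\delta})+\frac{|\{b:M_b\ge\kappa\delta\}|}D.$$
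Since $\sum_tt2^{-t}<\infty$ and $1/D\le\mu_b$, it follows that
$$\sum_\delta\delta\operatorname{cost}(Q^\delta)\lesssim\Phi.\tag{5}$$

**Step 5: telescoping.** Fix $i\in I$ and put $f_\delta=\delta\,\phi(h^\delta[i])$. Then $|f_\delta-g[i]|\le3R\delta$, and $f_\delta=0$ when $R\delta\ge|g[i]|$. Also $f_\delta-f_{2\delta}=\delta\psi_{Q^\delta}(i)$. Therefore $|\psi_{Q^\delta}(i)|\le9R$ and
$$g[i]=\sum_\delta\delta\,\psi_{Q^\delta}(i),\qquad\sum_\delta\delta\,|\psi_{Q^\delta}(i)|\le18\,|g[i]|.$$
Write $\psi_{Q^\delta}=\sum_{0<|u|\le9R}u\,1_{T(Q^\delta,u)}$, and split each set into tests using the components of $S(Q^\delta)$. Collecting the coefficients of each test gives (1). Costs add over components, so (5) gives (2). ∎

## 4. An exact nibble

Fix an instance with finite lists. A *slot* is a pair $(p,c)$, where $p$ is a port and $c$ is a colour in the union of the lists. Given a valid partial colouring, the slot is *free* if no edge with port $p$ has colour $c$. We associate a linear system with the colouring.

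* The *constraints* are the uncoloured edges and the free slots.
* An *option* is a pair $(e,c)$ such that $e$ is uncoloured, $c$ is in its list, and giving $e$ colour $c$ keeps the colouring valid. We identify it with the set of $k+1$ constraints consisting of $e$ and the slots $(p,c)$, where $p$ is a port of $e$.
* The *variables* are the options and the singletons $\{a\}$, where $a$ is a free slot.

Any two constraints lie in at most one common option. A *weighting* assigns a number $x_i>0$ to each variable so that
$$\sum_{i\ni a}x_i=1\qquad\text{for every constraint }a.$$
We call $x_a:=x_{\{a\}}$ the *slack* of the slot $a$. For a set $T$ of variables, write $x(T)=\sum_{i\in T}x_i$.

**Lemma 8.** *Let $D$ be a sufficiently large integer, and put $L=\log D$, $\eta=L^{-13/6}$ and $K=L^{16}$. Suppose a valid partial colouring has a weighting $x$ with*
$$x_i\ge1/D\ \text{ for every variable }i,\qquad x_i\le x_a/K\ \text{ for every option }i\text{ and slot }a\in i.\tag{6}$$
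*Declare any set of options to be active. Then the colouring has a valid extension, using only active options, with a weighting $x'$ such that every remaining variable $i$ satisfies*
$$x'_i=x_i\exp\Big(\sum_{a\in i}p_a-\eta1_{\{i\text{ active}\}}+O(\eta^2)\Big).\tag{7}$$
*Here $0\le p_a\le\eta$, and $p_a=0$ if $a$ lies in no active option.*

**Proof.** By (6), every option has weight at most $1/K$, and every constraint lies in at most $D$ variables.

**Step 1: the random extension.** In the forest case, each colour class is a collection of directed paths covering all vertices, where we allow one-vertex paths. Each path has two free slots in its colour, one at each end. Call these two slots *mates*. The two slots of an option are never mates.

Let $i^*$ be the option, if there is one, whose slots are the mates of the slots of the option $i$. Note that $(i^*)^*=i$. All references to $i^*$ are to be ignored when it does not exist, and in the matching case.

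Partition the constraints into *blocks*: each pair of mates is a block, and all other blocks are singletons. Two variables are *adjacent* if they meet a common block. The variables adjacent to a given one have total weight at most $2(k+1)$.

Give each active option $j$ an independent Poisson number of marks with mean $\eta x_j$. An option is *chosen* if it is marked and no other adjacent option is marked. Extend the colouring by all chosen options. This extension is valid: chosen options are disjoint, and in the forest case each old path is joined to at most one other path, by a single edge.

Say that an option $j$ *kills* a variable $i$ if $i\cap j\ne\emptyset$ or $j=i^*$. A variable is *dead* if a chosen option kills it. A constraint is *dead* if it lies in a chosen option. The other constraints and variables are *live*. They are exactly the constraints and variables of the extended colouring.

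An active option $i$ is chosen with probability $\eta x_i(1+O(\eta))$, and this probability is at most $\eta x_i$. Let $p_a$ be the probability that $a$ is dead. Then $p_a\le\eta$, it vanishes if $a$ lies in no active option, and
$$p_a=\eta\sum_{i\ni a,\ i\text{ active}}x_i+O(\eta^2).\tag{8}$$
Two given constraints of an option $i$ are both dead with probability at most $\eta x_i+\eta^2=O(\eta^2)$. Also, $i^*$ is chosen with probability $O(\eta^2)$. Hence every variable satisfies
$$\mathbb P(i\text{ dead})=\sum_{a\in i}p_a+O(\eta^2).$$
Define
$$w_i=\frac{x_i-\mathbb P(i\text{ chosen})}{\mathbb P(i\text{ live})}=x_i\Big(1+\sum_{a\in i}p_a-\eta1_{\{i\text{ active}\}}+O(\eta^2)\Big).\tag{9}$$
Set $y_i=1$ if $i$ is chosen, $y_i=w_i$ if $i$ is live, and $y_i=0$ otherwise. Then $\mathbb Ey_i=x_i$ exactly.

For a constraint $a$, let $Z_a$ be the total $x$-weight of the options $i\ni a$ for which either $i\setminus\{a\}$ contains a dead constraint or $i^*$ is chosen. If $a$ is live, then $Z_a$ is the weight of the dead variables containing $a$. As above,
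$$\mathbb EZ_a=\sum_{i\ni a}x_i\sum_{b\in i\setminus\{a\}}p_b+O(\eta^2)=O(\eta).\tag{10}$$

**Step 2: the tests.** Let $V$ be the set of constraints before the extension. For $\beta\in\mathbb R^V$, put
$$N(\beta)=\sum_ix_i\,|\beta[i]|,$$
where the sum is over all variables. Note that $\sum_{b\text{ slot}}x_b|\beta_b|\le N(\beta)\le\|\beta\|_1$.

For $a\ne b$, let $P_{ab}$ be the weight of the option containing both $a$ and $b$, or $0$ if there is none. Put $P_{aa}=0$. The matrix $P$ is symmetric with row sums at most $k$, and
$$(\beta+P\beta)_a=\sum_{i\ni a}x_i\beta[i].$$
Thus $\|\beta+P\beta\|_1\le(k+1)N(\beta)$.

Let $\beta'$ equal $\beta$ on slots and $-P\beta$ on edges, so that $\|\beta-\beta'\|_1\le N(\beta)$. Define a matrix $A$ by $A\beta=-P\beta'$. Put $g=A\beta$ and $\varepsilon=\beta-g$. Since $\varepsilon=(\beta+P\beta)-P(\beta-\beta')$, we have
$$\|\varepsilon\|_1\lesssim N(\beta),\qquad N(g)\lesssim N(\beta).\tag{11}$$

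The columns of $A$ indexed by edges vanish. For a slot $b$,
$$A_{ab}=-P_{ab}+\sum_{e\text{ edge}}P_{ae}P_{eb}.\tag{12}$$
Since $\sum_eP_{ae}\le1$, we get $\sum_b|A_{ab}|\le2k$, and (6) gives $|A_{ab}|\le2x_b/K$.

Apply Lemma 7 with $R=2k$, with $D^3$ in place of $D$, and with $I$ the set of variables. For $\Gamma$ take the square of the graph joining constraints that share an option. Take $\mu_b=2x_b/K$ for slots and $\mu_e=D^{-2}$ for edges. We obtain a family $\mathcal T$ that does not depend on the marks.

We have
$$\sum_e|\beta_e|\le N(\beta)+\sum_{b\text{ slot}}|\beta_b|\le(1+D)N(\beta),$$
so $\sum_{b\in V}\mu_b|\beta_b|\lesssim N(\beta)/K$. By (1), (2) and (11), every $\beta$ therefore has a representation $g[i]=\sum_{T\ni i}\alpha_T$ with
$$\sum_T|\alpha_T|x(T)\lesssim N(\beta),\qquad\sum_T|\alpha_T|\omega(T)\lesssim\Big(\frac{L^2}K+\frac{L^{3/2}}{\sqrt K}\Big)N(\beta)\lesssim\eta^3N(\beta).\tag{13}$$

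**Step 3: a good outcome.** Write $T^\dagger$ for the set of dead variables in $T$. We claim that some outcome satisfies, for all $a\in V$ and $T\in\mathcal T$,
$$|Z_a-\mathbb EZ_a|\le\eta^2,\tag{14}$$
$$|y(T)-x(T)|\lesssim\eta^2x(T)+\omega(T)/\eta,\qquad x(T^\dagger)\lesssim\eta x(T)+\omega(T)/\eta.\tag{15}$$

Adding a mark at $j$ can make $j$ chosen, or can remove from the chosen set at most $k+1$ options adjacent to $j$. It has no other effect on that set. For any set $T$ of variables, consider a function
$$F=\sum_{i\in T}u_i\,1_{\{\text{some option of }J_i\text{ is chosen}\}},$$
where $0\le u_i\le2x_i$ and $J_i$ is a fixed set of options that kill $i$. Put $d_j=\sum_{i\in T:\,j\in J_i}u_i$, and suppose that $d_j\le d$ for all $j$. Then
$$|\nabla_jF|\le d_j+\sum_{j'\text{ chosen and adjacent to }j}d_{j'}\lesssim d.$$
Each $J_i$ has weight at most $k+2$ and contains at most $k+2$ chosen options. Consequently, in every outcome,
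$$\sum_{j\text{ active}}x_j|\nabla_jF|\le\sum_jx_jd_j+2(k+1)\sum_{j'\text{ chosen}}d_{j'}\lesssim x(T).$$
Lemma 6 gives
$$\mathbb P(|F-\mathbb EF|>t)\le2\exp\Big(-\Omega\Big(\frac{t^2}{d(\eta x(T)+t)}\Big)\Big).\tag{16}$$

The function $Z_a$ has this form with $x(T)\le1$ and $d=(k+2)/K$, because two constraints share at most one option. So (14) fails for a given $a$ with probability at most $2e^{-\Omega(\eta^3K)}\le e^{-L^2}$.

Now fix $T\in\mathcal T$ and put $t=\eta^2x(T)+C_2\omega(T)/\eta$, where $C_2$ is a large constant. Both $x(T^\dagger)$ and $w(T^\dagger)$ have the above form with $d=O(1)$. Since $\eta x(T)\le t/\eta$, each is within $t$ of its mean except with probability $2e^{-\Omega(\eta t)}$.

Let $X$ be the number of chosen options in $T$. Put $M=\lceil t/\eta^2\rceil\ge x(T)$ and $X'=\min(X,M)$. Always $|\nabla_jX'|\le k+1$. If $X\ge M+k+1$, all these differences vanish. Otherwise,
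$$\sum_{j\text{ active}}\eta x_j|\nabla_jX'|\le\eta x(T)+2(k+1)\eta X\lesssim t/\eta.$$
By Lemma 6, $X'$ is within $t$ of its mean except with probability $2e^{-\Omega(\eta t)}$. The total number $Y\ge X$ of marks on $T$ is Poisson with mean at most $\eta M$. So both $\mathbb P(X\ne X')$ and $\mathbb E(X-X')$ are at most $\mathbb Ee^{Y-M}\le e^{-M/2}$.

We have $y(T)=X+w(T)-w(T^\dagger)$, $\mathbb Ey(T)=x(T)$ and $\mathbb Ex(T^\dagger)\lesssim\eta x(T)$. Thus (15), with suitable constants, fails for $T$ with probability at most
$$7e^{-\Omega(\eta t)}\le D^{-8}e^{-\omega(T)}e^{-|T|/D^2}.$$
The last inequality uses $x(T)\ge|T|/D$, $\omega(T)\ge L$ and the choice of $C_2$.

We apply Lemma 5. Give the failure of (15) for $T$ the *support* $T$ and the value $z=D^{-8}e^{-\omega(T)}$. Give the failure of (14) for $a$ the support $\{i:i\ni a\}$ and the value $z=D^{-8}$. In both cases, an event with support $S$ has probability at most $ze^{-|S|/D^2}$.

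An event is determined by the marks within two adjacency steps of its support. There are $O(D^4|S|)$ variables within four steps of $S$. By Lemma 7(i), the values $z$ of all events whose support contains a given variable sum to $O(D^{-8})$. The product in Lemma 5 is therefore at least $\exp(-O(|S|/D^4))\ge e^{-|S|/D^2}$. This proves the claim. Fix such an outcome.

**Step 4: restoring the equations.** Put $r_a=\sum_{i\ni a}y_i-1$. If $a$ is dead, then $r_a=0$. If $a$ is live, then (8), (9), (10) and (14) give
$$r_a=-Z_a+\sum_{i\ni a}x_i\Big(\sum_{b\in i}p_b-\eta1_{\{i\text{ active}\}}\Big)+O(\eta^2)=\mathbb EZ_a-Z_a+O(\eta^2)=O(\eta^2).$$

For any $\beta\in\mathbb R^V$, write $\beta=g+\varepsilon$ as in Step 2. By (11), (13) and (15),
$$|\langle\beta,r\rangle|\le\|\varepsilon\|_1\|r\|_\infty+\Big|\sum_T\alpha_T\big(y(T)-x(T)\big)\Big|\lesssim\eta^2N(\beta).\tag{17}$$
We need this estimate with only live variables on the right. Split $N=N_{\rm live}+N_{\rm dead}$ according to the status of the variables.

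Let $\beta$ be any vector on the live constraints. For every $a\in V$ we have $\sum_{b\text{ dead}}P_{ab}\le kZ_a=O(\eta)$. By (12), also $\sum_{b\text{ dead}}|A_{ab}|=O(\eta)<1$. The principal submatrix of $\mathrm{Id}-A$ on the dead constraints is therefore invertible. So we can extend $\beta$ to $V$ in such a way that $\varepsilon=\beta-A\beta$ vanishes on all dead constraints. For this extension, (11), (13) and (15) give
$$N_{\rm dead}(\beta)\le N_{\rm dead}(g)+N_{\rm dead}(\varepsilon)\le\sum_T|\alpha_T|\,x(T^\dagger)+\sum_{a\text{ live}}|\varepsilon_a|Z_a\lesssim\eta N(\beta).$$
Hence $N(\beta)\le2N_{\rm live}(\beta)$. By (17), there is a constant $C_3$ such that every vector $\beta$ on the live constraints satisfies
$$|\langle\beta,r\rangle|\le C_3\eta^2\sum_{i\text{ live}}x_i\,|\beta[i]|.$$
The right side is the support function of the compact convex set
$$\Big\{\sum_{i\text{ live}}\zeta_i1_i:\ |\zeta_i|\le C_3\eta^2x_i\Big\}.$$
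By the separating hyperplane theorem, this set contains $-r$. With the corresponding coefficients, put $x'_i=w_i+\zeta_i$ for each live $i$. Then $\sum_{i\ni a}x'_i=1$ for every live $a$, and (9) gives (7). ∎

## 5. Proof of Theorem 4

Put $D=\Delta^6$, and define $L,\eta,K$ as in Lemma 8. Let
$$s=L^{17}\Delta^{-1/(k-1)},\qquad\theta=\frac1{64k}.$$
Let $\rho=2^{-J}$ be the smallest integer power of $2$ that is at least $Ls+100\log(\Delta m)/\Delta$. Then
$$\rho\Delta\lesssim\Delta^{1-1/(k-1)}\log^{18}\Delta+\log m.$$

If $\Delta$ is bounded or $\rho>1/16$, a sufficiently large $C$ makes all lists have size at least $2k\Delta$. We can then greedily give different colours to any two edges that share a vertex. So assume that $\Delta$ is large and $\rho\le1/16$. Note that $2^J\le\Delta$ and $J\le L$.

Shorten every list to size $q=\lceil(1+8\rho)\Delta\rceil\le2\Delta$, treating equal lists in the same way.

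### Levels and the initial weighting

Give each colour an independent *level* in $\{0,\dots,J\}$, with $\mathbb P(\text{level}\ge j)=2^{-j}$. We want every list to satisfy
$$2^{-j}\Delta/4\ \le\ \#\{\text{colours of level }j\text{ in the list}\}\ \le\ 4\cdot2^{-j}\Delta\qquad(0\le j\le J).\tag{18}$$
By Chernoff's inequality, a given list fails with probability at most $2(J+1)e^{-\rho\Delta/16}\le(\Delta m)^{-4}$. It meets at most $2\Delta m$ distinct lists. By Lemma 5, we can fix levels for which (18) holds for every list. Options and slots inherit the level of their colour.

Put $\sigma_j=1-2^js$ for $j<J$, and $\sigma_J=\theta$. Here $2^js\le s/\rho\le1/L$ for all $j\le J$. Let $S_e$ be the sum of $\sigma_{\text{level}(c)}$ over the list of $e$. By (18),
$$2\Delta\ge S_e\ge q-4\rho\Delta-4Js\Delta\ge\Delta.$$
Starting from the empty colouring, give the option $(e,c)$ weight $x^0_{(e,c)}=\sigma_{\text{level}(c)}/S_e=\Theta(1/\Delta)$. The options at a slot of level $j$ have total weight at most $\sigma_j$. Assign the remaining weight to its slack. This gives a weighting $x^0$ in which every slot of level $j$ has slack at least $2^js$, and every slot of level $J$ has slack at least $1-\theta$.

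### The iteration

We run phases $j=0,\dots,J-1$. In phase $j$ we apply Lemma 8 exactly $\lceil4\eta^{-1}\log\Delta\rceil$ times, with the options of level $j$ active. We must check that (6) holds before every application.

At any time, let $G_a=\exp(\sum p_a)\ge1$, where the sum is over the steps so far. Let $\tau_i$ be $\eta$ times the number of steps in which $i$ has been active. There are $O(L^2/\eta)$ steps in total, and $\eta L^2=o(1)$. So (7) gives, uniformly over all remaining options $i$ and free slots $a$,
$$x_i=(1+o(1))\,x_i^0\,e^{-\tau_i}\prod_{b\in i}G_b,\qquad x_a=(1+o(1))\,x_a^0G_a.\tag{19}$$
Since $\tau_i\le4\log\Delta+\eta$ and $s\ge1/\Delta$, all weights are $\Omega(\Delta^{-5})$. This gives the first part of (6).

Consider any time during phase $j$, including its end, and an uncoloured edge $e$. No colour of level $j+1$ has been used. So all original options of that level at $e$ remain. They have $\tau_i=0$, and their slots have $G_a=1$. By (18), their initial weights sum to $\Omega(2^{-j})$. Their current weights sum to at most $1$, so (19) yields
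$$G_e\lesssim2^j.\tag{20}$$

Now let $i$ be an option of level $l$ at $e$, and let $a$ be one of its slots.

* **If $l>j$,** then $x_i\lesssim2^j/\Delta$ and $x_a\gtrsim2^js$. Hence $x_i/x_a\lesssim1/(\Delta s)\le L^{-17}$.

* **If $l=j$,** then each slot $b$ of $i$ satisfies two bounds. First, $G_b\le e^{\tau_i}$, because $p_b\le\eta$ in this phase and $p_b=0$ earlier. Second, $G_b\lesssim x_b/(2^js)\le1/(2^js)$ by (19). Use the first bound for one slot other than $a$, and the second for all the remaining slots. With (20), this gives
$$\frac{x_i}{x_a}\lesssim\frac{2^j}{\Delta(2^js)^{k-1}}\le\frac1{\Delta s^{k-1}}\le L^{-17}.$$

* **If $l<j$,** then $e^{-\tau_i}\le\Delta^{-4}$, and each slot $b$ of $i$ has $G_b\lesssim1/s$. Hence
$$x_i\lesssim(2^j/\Delta)\,\Delta^{-4}s^{-k}\le\Delta^{-2}.\tag{21}$$
Since $x_a\gtrsim s\ge1/\Delta$, we get $x_i/x_a\lesssim1/\Delta$.

In every case $x_i\le x_a/K$ for large $\Delta$. So (6) holds throughout, and all phases can be completed.

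### The remaining edges

After the last phase, the estimate (21) holds for every option of level less than $J$. The options of level $J$ at each uncoloured edge therefore have total weight $1-O(1/\Delta)\ge1/2$. By (19), the options at any slot of level $J$ have total weight at most $\theta+o(1)\le2\theta$. No colour of level $J$ has been used.

Let each uncoloured edge $e$ independently pick a colour $c$ of level $J$ with probability proportional to $x_{(e,c)}$. This probability is at most $2x_{(e,c)}$. For every two such edges sharing a vertex and every colour available to both, consider the bad event that both pick this colour.

The vertices of an edge carry at most $2k$ ports. So the bad events involving a given edge have total probability at most $2k\cdot4\theta=1/8$. Each bad event involves two edges, and thus Lemma 5 applies with $z_B=2\mathbb P(B)$.

In an outcome with no bad event, every colour class of level $J$ is a matching. Together with the earlier colours, this gives a valid colouring of all edges from their lists. ∎

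## 6. What remains open

We have not optimised the exponent $18$. The method needs polylogarithmic slack for its concentration estimates, so it does not give the exact Linear Arboricity Conjecture or a constant additive error.

The term $\log m$ in Theorem 4 is used only to choose levels satisfying (18). When there are arbitrarily many distinct lists, such levels need not exist. It remains open whether the term $\log n$ can be removed from Theorem 2.
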